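\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\E}{\mathsf E}
\newcommand{\Cz}{\mathsf C_z}
\newcommand{\Cau}{\mathcal C}
\newcommand{\bW}{\mathbf W}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bR}{\mathbf R}
\newcommand{\bF}{\mathbf F}
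\newcommand{\ba}{\mathbf a}
\newcommand{\bk}{\mathbf k}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks[1]

\title[Two-weight inequalities with matrix weights]{Two-weight $L^p$ inequalities with matrix weights for the Christ--Goldberg maximal operator and the Hilbert transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the two-weight inequality for the Christ--Goldberg maximal operator with arbitrary matrix weights. For $1<p\le q<\infty$, both the strong-type norm and the multiplier weak-type norm are attained, up to constants, on test functions indexed by one cube and one vector. This is the matrix form of Sawyer's theorem. For all $1<p,q<\infty$, we also characterize the $L^p\to L^q$ boundedness of the Hilbert transform with two matrix weights, by a quadratic Poisson condition and quadratic testing on dyadic intervals. No doubling, $A_\infty$, energy or invertibility hypothesis is made.
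\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and motivations}
Let $W$ be a $d\times d$ matrix weight on $\R^n$ and let $1<p<\infty$. The maximal operator of Christ and Goldberg~\cite{CG,Go} is
\[
 M_{W,p}f(x)=\sup_{Q\ni x}\frac1{|Q|}\int_Q|W(x)^{1/p}W(y)^{-1/p}f(y)|\dd y .
\]
Its largest possible norm under the constraint $[W]_{A_p}\le t$ is now known. For the strong type the order is $t^{1/(p-1)}$~\cite{IM}. For the multiplier weak type, that is, from $L^p$ to $L^{p,\infty}$, it is $t^{\min\{2/p,1/(p-1)\}}$. This is due to Lerner, Li, Ombrosi and Rivera-R\'ios~\cite{LLOR}, and Cen and Lu~\cite{CL} removed the last logarithm. The corresponding questions for the Hilbert transform were answered in~\cite{DPTV,JQWX} for the strong type and in~\cite{BYY} for the weak type.

These results describe the worst weight in a class. They do not give the norm for a given weight, and they do not apply when the weights on the two sides are unrelated. In the scalar theory both tasks are carried out by testing theorems. Sawyer~\cite{Sa} proved the one for the maximal operator. For the Hilbert transform on $L^2$, the testing conjecture of Nazarov, Treil and Volberg was proved by Lacey, Sawyer, Shen and Uriarte-Tuero~\cite{LSSU} and Lacey~\cite{La}, and Hyt\"onen~\cite{Hy} allowed common atoms. For $p\ne2$, Hyt\"onen and Vuorinen proposed quadratic testing conditions. Sawyer and Wick~\cite{SW} proved that these suffice when $4/3<p<4$, there are no common atoms, and an energy side condition holds.

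For two matrix weights, the literature known to us contains sufficient conditions~\cite{KP,CIM}, the $L^2$ Carleson embedding theorem of Culiuc and Treil~\cite{CT}, and an $L^2$ testing theorem for well localized dyadic operators~\cite{BCTW}. There is a concrete obstruction to copying the scalar arguments. They choose principal cubes by means of the weighted dyadic maximal function, and Nazarov, Petermichl, \v Skreb and Treil~\cite{NPST} showed that its convex body analogue is unbounded. Moreover, a matrix weight cannot be absorbed into the measure when $p\neq2$, so even the form of the test functions has to be found.

\subsection{The problem and the main results}
Throughout, $\mu$ and $\nu$ are locally finite Borel measures, and $U,V$ are Borel functions with values in the complex $d\times d$ matrices. They need not be invertible. We assume $|U|\in L^{p'}_{\mathrm{loc}}(\mu)$, where $p'=p/(p-1)$. For a $\C^d$-valued function $f$ on $\R^n$ and a fixed $0\le\alpha<n$, put
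\[
 M_{V,U}f(x)=\sup_{Q\ni x}|Q|^{\alpha/n-1}\int_Q|V(x)U(y)f(y)|\dd\mu(y).
\]
For Lebesgue measure, $\alpha=0$, $V=W^{1/p}$ and $U=W^{-1/p}$, this is $M_{W,p}$. On the line, for $\delta>0$ and compactly supported $f$, put
\[
 H_\delta f(x)=V(x)\int_{|x-y|>\delta}\frac{U(y)f(y)}{x-y}\dd\mu(y).
\]

\begin{problem}\label{prob}
For which $U,V,\mu,\nu$ is $M_{V,U}$ bounded from $L^p(\mu)$ to $L^q(\nu)$, or to $L^{q,\infty}(\nu)$? For which are the $H_\delta$ uniformly bounded from $L^p(\mu)$ to $L^q(\nu)$?
\end{problem}

For a cube $Q$ and $e\in\C^d$, the test function for the maximal operator is
\[
 f_{Q,e}=\one_Q|U^*e|^{p'-2}U^*e,\qquad
 \norm{f_{Q,e}}_{L^p(\mu)}^p=\int_Q|U^*e|^{p'}\dd\mu .
\]

\begin{theorem}[Sawyer's theorem for matrix weights]\label{thm:M}
Let $1<p\le q<\infty$, and let $Y$ be $L^q(\nu)$ or $L^{q,\infty}(\nu)$. Then
\begin{equation}\label{eq:M}
 \norm{M_{V,U}}_{L^p(\mu)\to Y}\eqsim_{n,d,p}
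 \sup_{Q,\,e}\frac{\norm{\one_QM_{V,U}f_{Q,e}}_Y}{\norm{f_{Q,e}}_{L^p(\mu)}} .
\end{equation}
The equivalence remains true if the cubes in the definition of $M_{V,U}$ and in \eqref{eq:M} are restricted to an arbitrary subfamily of a dyadic grid.
\end{theorem}

We turn to the Hilbert transform, and assume also that $|V|\in L^q_{\mathrm{loc}}(\nu)$. For $z$ in the upper half-plane $\C_+$, define an operator of rank at most $d$ by
\[
 \mathcal P_zf(x)=\frac{\im z}{x-\bar z}\,V(x)\int\frac{U(y)f(y)}{y-z}\dd\mu(y).
\]
The test functions now contain a matrix parameter. They are
\begin{equation}\label{eq:b}
 b_{I,A,e}=\one_I|U^*A|^{p'-2}U^*e,
\end{equation}
where $I$ is a dyadic interval, $A$ is an invertible matrix and $e\in\C^d$. Let $\mathcal A$ and $\mathcal T$ be the best constants in
\begin{align}
 \Big\|\Big(\sum_i|\mathcal P_{z_i}f_i|^2\Big)^{1/2}\Big\|_{L^q(\nu)}
 &\le\mathcal A\Big\|\Big(\sum_i|f_i|^2\Big)^{1/2}\Big\|_{L^p(\mu)},\label{eq:A}\\
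 \Big\|\Big(\sum_i|\one_{I_i}H_\delta b_{I_i,A_i,e_i}|^2\Big)^{1/2}\Big\|_{L^q(\nu)}
 &\le\mathcal T\Big\|\Big(\sum_i|b_{I_i,A_i,e_i}|^2\Big)^{1/2}\Big\|_{L^p(\mu)},\label{eq:T}
\end{align}
over all finite families and all $\delta>0$. The dual constant $\mathcal T^*$ is obtained from $\mathcal T$ by exchanging $(\mu,U,p)$ with $(\nu,V^*,q')$.

\begin{theorem}[The Hilbert transform with two matrix weights]\label{thm:H}
Let $1<p,q<\infty$. Suppose that $V(x)U(x)=0$ at every common atom $x$ of $\mu$ and $\nu$. Then
\[
 \sup_{\delta>0}\norm{H_\delta}_{L^p(\mu)\to L^q(\nu)}\eqsim_{d,p,q}\mathcal A+\mathcal T+\mathcal T^* .
\]
\end{theorem}

The hypothesis on atoms is void for Lebesgue measure, so all pairs of matrix weights with the stated local integrability are covered. If $d=1$ and $U=V=1$, then \eqref{eq:T} is the local quadratic testing condition of Hyt\"onen and Vuorinen. The point of Theorem~\ref{thm:H} is the case $d\ge2$, $(p,q)\ne(2,2)$, in which the parameter $A$ matters.

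\begin{corollary}[One weight, single tests and commutators]\label{cor}
\leavevmode
\begin{enumerate}
\item If $|W^{-1/p}|\in L^{p'}_{\mathrm{loc}}$, then the strong and the multiplier weak norm of $M_{W,p}$ are comparable to the corresponding testing constants on the functions $\one_Q|W^{-1/p}e|^{p'-2}W^{-1/p}e$. The constants depend only on $n,d,p$.
\item If $p\le2\le q$, then in Theorem~\ref{thm:H} it suffices to use families with one member.
\item Let $k\ge1$ and let $\beta$ be a scalar function with $\beta^k\in L^{p'}_{\mathrm{loc}}(\mu)\cap L^q_{\mathrm{loc}}(\nu)$. For every pair $\mu,\nu$, Theorem~\ref{thm:H} with $d=k+1$ characterizes the uniform $L^p(\mu)\to L^q(\nu)$ boundedness of the truncated commutators with kernel $(\beta(x)-\beta(y))^k/(x-y)$.
\end{enumerate}
\end{corollary}

\begin{remark}[Methods and scope]
In Theorem~\ref{thm:M}, principal cubes are replaced by stopping times for the sensitivity of a vector with respect to an $L^1$ seminorm. Sensitivities come from sampling theory~\cite{LS}. Their integral is at most $d$, and they are monotone along nested cubes.

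Theorem~\ref{thm:H} is reduced to $L^2$ by a change of density in the manner of Maurey and Rubio de Francia. The usual $A_1$ majorant is replaced by a fixed point, which also produces the matrices $A$. The $L^2$ problem that results is a local $Tb$ theorem with matrix weights. A scalar two-weight local $Tb$ theorem with energy hypotheses is in~\cite{SSU}. We use a Wiener--Hopf factorization to replace the local test functions by one global function, so that no stopping time is needed. Combining Green's formula with Bellman functions follows Petermichl and Wittwer~\cite{PW}. The one-parameter family of Bellman functions, with polynomial interpolation in the parameter, is an idea of Culiuc and Treil~\cite{CT}.

We do not treat $q<p$ in Theorem~\ref{thm:M}, or common atoms with $VU\neq0$ in Theorem~\ref{thm:H}. The dependence on $d$ is not optimized.
\end{remark}

\subsection{Organization}
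Section~\ref{sec:main} states the auxiliary results and deduces the theorems from them. Section~\ref{sec:aux} proves the auxiliary results.

\subsection{Notation}
Cubes are half-open and axis-parallel. For a matrix $A$, $|A|$ is the Hilbert--Schmidt norm, $\norm A$ is the operator norm, and $\re A=(A+A^*)/2$. We write $\ip\xi\eta=\eta^*\xi$. Expressions such as $|\xi|^{p'-2}\xi$ and \eqref{eq:b} are zero where the vector vanishes. For $w\in\C_+$ we put
\begin{gather*}
 k_w(t)=\frac1{t-w},\qquad P_w(t)=\frac{\im w}{|t-w|^2},\\
 W_1(w)=\int P_wUU^*\dd\mu,\qquad W_2(w)=\int P_wV^*V\dd\nu .
\end{gather*}
When these are finite, the norm of $\mathcal P_w:L^2(\mu)\to L^2(\nu)$ is $\norm{W_2(w)^{1/2}W_1(w)^{1/2}}$. The \emph{dual} of a statement about $H_\delta$ is the one with $(\mu,U)$ and $(\nu,V^*)$ exchanged. This exchange turns $H_\delta$ into $-H_\delta^*$.

On the unit disc $\D$, harmonic and holomorphic functions are assumed to be so near $\overline\D$. We denote by $\E_zF$ the Poisson integral at $z$ of $F|_\T$, and by $\Gamma_z$ the positive Green potential with $\E_zF-F(z)=\Gamma_z(\Delta F)$. The real partial derivatives are $\partial_1,\partial_2$, and $\Delta=4\partial\bar\partial$. For harmonic $X$, let $\Cz X$ be the holomorphic function that vanishes at $z$ and has derivative $\partial X$. For harmonic vectors $X,Z$, Green's formula gives
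\begin{equation}\label{eq:sym}
 \E_z[Z^*\Cz X]=4\Gamma_z[(\partial Z)^*\partial X]=\E_z[(\Cz Z)^*X].
\end{equation}

\section{Proofs of the main results}\label{sec:main}
\subsection{Auxiliary lemmas}
Theorem~\ref{thm:M} needs only the first lemma.

\begin{lemma}[Sensitivities]\label{lem:sens}
Let $(\Omega,\nu)$ be a finite measure space and let $a:\Omega\to\C^d\setminus\{0\}$ be bounded and measurable. For measurable $E\subseteq\Omega$ and $x\in E$, set
\[
 \tau_E(x)=\sup\Big\{|\ip\xi{a(x)}|:\ \int_E|\ip\xi a|\dd\nu\le1\Big\}\in(0,\infty].
\]
Then $\int_E\tau_E\dd\nu\le d$, and $\tau_F\le\tau_E$ on $E$ if $E\subseteq F$. For every $d\times d$ matrix $B$,
\begin{gather}
 |Ba(x)|\le\tau_E(x)\int_E|Ba|\dd\nu\qquad\text{if }\tau_E(x)<\infty,\label{eq:sens1}\\
 \Big(\int_E|Ba|\dd\nu\Big)^2\le d\int_E\int_E|\ip{Ba(x)}{Ba(x')}|\dd\nu(x')\dd\nu(x).\label{eq:sens2}
\end{gather}
\end{lemma}

Theorem~\ref{thm:H} is deduced from the next two results.

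\begin{lemma}[Accretive weights]\label{lem:weight}
Let $1<s<\infty$, let $\mathcal I$ be a finite family of dyadic intervals, and let $|U|\in L^s(\mu)$ with $U\ne0$ almost everywhere. Let $G_0\ge0$ and $\norm{G_0}_{L^s(\mu)}\le1$. There are $\eta>0$, a function $G\ge G_0+\eta|U|$ with $\norm G_{L^s(\mu)}\le3$, and invertible matrices $A_I$, such that $v=G^{2-s}$ and $m_I=|U^*A_I|^{s-2}$ satisfy
\begin{equation}\label{eq:accr}
 \int_I(m_I^2v+v^{-1})\,UU^*\dd\mu\le K\int_Im_I\,UU^*\dd\mu\qquad(I\in\mathcal I).
\end{equation}
The constant $K$ depends only on $s$.
\end{lemma}

\begin{proposition}[A local $Tb$ theorem with matrix weights]\label{prop:Tb}
Let $\mu,\nu$ have compact support in $\R$, let $|U|\in L^2(\mu)$ and $|V|\in L^2(\nu)$, and let $\delta>0$, $\Lambda\ge1$. Suppose that $\norm{W_2^{1/2}W_1^{1/2}}\le\Lambda$ on $\C_+$. Suppose that for every dyadic $J$ with $|J|>\delta/2$ and every $g\in L^2(\mu)$ supported in $J$, there is $b$ supported in $J$ with
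\[
 \int Ub\dd\mu=\int Ug\dd\mu,\qquad
 \norm b_{L^2(\mu)}+\norm{\one_JH_\delta b}_{L^2(\nu)}\le\Lambda\norm g_{L^2(\mu)},
\]
and that the dual statement holds. Then $\norm{H_\delta}_{L^2(\mu)\to L^2(\nu)}\le C(d,\Lambda)$.
\end{proposition}

The proof of Proposition~\ref{prop:Tb} uses three further facts.

\begin{proposition}[The theorem on the disc]\label{prop:disc}
Let $W_1,W_2$ be harmonic $d\times d$ matrix functions, positive definite on $\overline\D$, with $\norm{W_2^{1/2}W_1^{1/2}}\le\Lambda$ on $\D$, where $\Lambda\ge1$. Suppose that for all $z\in\D$ and $e\in\C^d$ there is a harmonic $X$ with
\[
 X(z)=W_1(z)e,\qquad
 \E_z\big(|W_1^{-1/2}X|^2+|W_2^{1/2}\Cz X|^2\big)\le\Lambda^2e^*W_1(z)e,
\]
and that the same holds with $W_1$ and $W_2$ exchanged. Then, for all harmonic $\Phi$ and all $z\in\D$,
\[
 \E_z|W_2^{1/2}\Cz\Phi|^2\le C(d,\Lambda)\,\E_z|W_1^{-1/2}\Phi|^2 .
\]
\end{proposition}

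\begin{lemma}[Interpolation of resolvents]\label{lem:interp}
Let $E$ be an $m\times m$ matrix with eigenvalues in $[0,1]$. Let $t_0\in\{0,-1\}$ and $\det(I+t_0E)>0$. Then
\[
 (I+t_0E)^{-1}=\sum_{t=1}^mc_t(I+tE)^{-1},\qquad |c_t|\le\frac{C_m}{\det(I+t_0E)} .
\]
\end{lemma}

\begin{lemma}[A matrix Hardy inequality]\label{lem:hardy}
For $1\le j\le N$, let $L_j$ be a bounded map from a Hilbert space to $\C^d$ and let $\beta_j\ge0$ be a $d\times d$ matrix. Put $A_l=\sum_{j\le l}L_jL_j^*$ and $B_l=\sum_{j\ge l}\beta_j$. If $\norm{A_l^{1/2}B_l^{1/2}}\le1$ for all $l$, then
\[
 \sum_l\Big|\beta_l^{1/2}\sum_{j\le l}L_jf_j\Big|^2\le C_d\sum_j\norm{f_j}^2 .
\]
\end{lemma}

\subsection{The maximal operator}
\begin{proof}[Proof of Theorem~\ref{thm:M}]
Let $\mathfrak T$ be the right side of \eqref{eq:M}. It is at most the norm, so we prove the converse bound. Put $s=p'$ and $c_Q=|Q|^{\alpha/n-1}$. Constants depend only on $n,d,p$.

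\emph{Linearization.} Each cube lies in a cube of comparable size from one of $3^n$ dyadic grids. Also $|V\xi|\le\sum_k|\ip\xi{V^*e_k}|$, where $(e_k)$ is the standard basis. By monotone convergence it therefore suffices to bound
\[
 Lf(x)=c_{Q(x)}\int_{Q(x)}|\ip{U(y)f(y)}{v(x)}|\dd\mu(y).
\]
Here $v=V^*e_k$, and $x\mapsto Q(x)\ni x$ is a Borel map from a bounded set into a finite family $\mathcal F$ of cubes from one grid. Off that set $Lf=0$. Only cubes of $\mathcal F$ will be tested, which gives the last assertion of the theorem.

Let $g\ge0$ be bounded, with $\int g^{q'}\dd\nu=1$, and supported in a part of that set on which $v$ is bounded. If $Y=L^{q,\infty}(\nu)$, take $g$ to be a multiple of an indicator. It suffices to bound $\int gLf\dd\nu$ for all such $g$. Let $\gamma=g^{q'}\nu$, a probability measure. Since $q'\le s$, in both cases
\begin{equation}\label{eq:Ydual}
 \int_BgF\dd\nu\le q'\norm F_Y\,\gamma(B)^{1/q'}\le s\norm F_Y\,\gamma(B)^{1/s}\qquad(F\ge0).
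\end{equation}
Set $a(x)=c_{Q(x)}g(x)v(x)$ and $\Omega=\{a\ne0\}$. Then $\int gLf\dd\nu\le\int|f|h\dd\mu$, where
\[
 h(y)=\int_\Omega\one_{Q(x)}(y)\,|U(y)^*a(x)|\dd\nu(x).
\]
The function $h$ belongs to $L^s(\mu)$. We must show that $\norm h_{L^s(\mu)}\lesssim\mathfrak T$.

\emph{A pointwise inequality.} For $Q\in\mathcal F$, let $\Omega_Q=\{x\in\Omega:Q(x)\supseteq Q\}$ and $\tau_Q=\tau_{\Omega_Q}$. After removing a null set, all $\tau_Q$ are finite. By Lemma~\ref{lem:sens},
\begin{equation}\label{eq:tau}
 \int_{\Omega_Q}\tau_Q\dd\nu\le d,\qquad
 |U(y)^*a(x')|\le\tau_Q(x')h(y)\quad(y\in Q,\ x'\in\Omega_Q).
\end{equation}
Fix $y$ with $h(y)>0$, and write $u(x)=U(y)^*a(x)$. The cubes of $\mathcal F$ that contain $y$ are nested. Hence \eqref{eq:sens2} and symmetry give
\[
 h(y)^2\le2d\int_{\{x\in\Omega:\,y\in Q(x)\}}\int_{\Omega_{Q(x)}}|\ip{u(x)}{u(x')}|\dd\nu(x')\dd\nu(x).
\]
By \eqref{eq:tau}, the pairs with $|u(x')|\le\tau_{Q(x)}(x')h(y)/(4d^2)$ contribute at most $h(y)^2/2$ to the right side. For all other pairs, $|u(x')|/\tau_{Q(x)}(x')$ lies between $h(y)/(4d^2)$ and $h(y)$. Therefore
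\[
 h(y)^s\lesssim\int_{\{x\in\Omega:\,y\in Q(x)\}}\int_{\Omega_{Q(x)}}
 \big|\ip{u(x)}{|u(x')|^{s-2}u(x')}\big|\,\tau_{Q(x)}(x')^{2-s}\dd\nu(x')\dd\nu(x).
\]
Integrating in $y$ produces the test functions:
\begin{equation}\label{eq:hs}
 \int h^s\dd\mu\lesssim\int_\Omega\int_{\{x\in\Omega:\,Q(x)\subseteq Q(x')\}}
 \tau_{Q(x)}(x')^{2-s}\,g(x)\,Lf_{Q(x),a(x')}(x)\dd\nu(x)\dd\nu(x').
\end{equation}

\emph{Stopping cubes.} Fix $x'\in\Omega$ and $k\in\mathbb Z$. Let $\mathcal R_k(x')$ consist of the maximal $R\in\mathcal F$ with $R\subseteq Q(x')$ and $2^{k-1}<\tau_R(x')\le2^k$. For such $R$ let
\[
 B(x',k,R)=\{x\in\Omega:\ Q(x)\subseteq R,\ 2^{k-1}<\tau_{Q(x)}(x')\le2^k\}.
\]
For fixed $x'$, these sets partition the inner domain in \eqref{eq:hs}. On $B(x',k,R)$ we have $Lf_{Q(x),a(x')}(x)\le\one_R(x)M_{V,U}f_{R,a(x')}(x)$. So \eqref{eq:Ydual} gives
\[
 \int h^s\dd\mu\lesssim\mathfrak T\int_\Omega\sum_k\sum_{R\in\mathcal R_k(x')}
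 2^{k(2-s)}\Big(\int_R|U^*a(x')|^s\dd\mu\Big)^{1/p}\gamma(B(x',k,R))^{1/s}\dd\nu(x').
\]
Since $2-s=(1-s)/p+1/s$, H\"older's inequality bounds this by $\mathfrak T K_1^{1/p}K_2^{1/s}$, where
\[
 K_1=\int_\Omega\sum_{k,R}2^{k(1-s)}\int_R|U^*a(x')|^s\dd\mu\dd\nu(x'),\qquad
 K_2=\int_\Omega\sum_{k,R}2^k\gamma(B(x',k,R))\dd\nu(x').
\]
The first estimate in \eqref{eq:tau} gives
\[
 K_2\le2\int_\Omega\int_{\Omega_{Q(x)}}\tau_{Q(x)}(x')\dd\nu(x')\dd\gamma(x)\le2d .
\]
For $K_1$, fix $x'$ and $y$. For each $k$, at most one $R\in\mathcal R_k(x')$ contains $y$. If one does, then $y\in Q(x')$ and $2^k\ge|U(y)^*a(x')|/h(y)$ by \eqref{eq:tau}. Summing the geometric series in $k$,
\[
 K_1\lesssim\int\!\!\int_\Omega\one_{Q(x')}(y)\,|U(y)^*a(x')|\,h(y)^{s-1}\dd\nu(x')\dd\mu(y)=\int h^s\dd\mu .
\]
Thus $\norm h_{L^s(\mu)}^s\lesssim\mathfrak T\norm h_{L^s(\mu)}^{s/p}$, which means $\norm h_{L^s(\mu)}\lesssim\mathfrak T$.
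\end{proof}

\subsection{The Hilbert transform}
\begin{proof}[Necessity in Theorem~\ref{thm:H}]
Let $\mathcal N=\sup_\delta\norm{H_\delta}$. By the Khintchine--Kahane inequalities, the $\ell^2$-valued extensions of $H_\delta$ and $H_\delta^*$ have norm at most $C_{p,q}\mathcal N$. This bounds $\mathcal T$ and $\mathcal T^*$.

For $\mathcal A$ we use Blaschke factors, as in~\cite{LT}. The function $\theta_z(t)=(t-z)/(t-\bar z)$ is unimodular on $\R$, and
\[
 \frac{1-\theta_z(x)/\theta_z(y)}{x-y}=\frac{-2i\im z}{(x-\bar z)(y-z)} .
\]
Hence $H_\delta f-\theta_zH_\delta(f/\theta_z)\to-2i\mathcal P_zf$ as $\delta\to0$, $\nu$-almost everywhere. The diagonal contributes nothing, by the hypothesis on common atoms. The $\ell^2$-valued bound and Fatou's lemma give $\mathcal A\lesssim\mathcal N$.
\end{proof}

We shall use Ky Fan's lemma~\cite[9.10]{DJT} in the following form. Let $\mathcal K$ be a compact convex subset of a Hausdorff topological vector space. Consider a convex family of real, convex, lower semicontinuous functions on $\mathcal K$. If each of them is nonpositive at some point, then all are nonpositive at a common point.

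\begin{proof}[Sufficiency in Theorem~\ref{thm:H}]
Multiplying $V$ by a constant, we may assume $\mathcal A+\mathcal T+\mathcal T^*\le1$. Write
\[
 (\mu_1,U_1,p_1)=(\mu,U,p),\qquad(\mu_2,U_2,p_2)=(\nu,V^*,q'),\qquad s_j=p_j' .
\]
Fix $\delta>0$ and compactly supported unit vectors $f_j\in L^{p_j}(\mu_j)$. We show that $|\int\ip{H_\delta f_1}{f_2}\dd\nu|\le C$, where constants depend only on $d,p,q$. Choose $2^m>\delta$ such that $I_0=[-2^m,2^m)$ contains the supports, and restrict $\mu_j$ to $I_0\cap\{U_j\ne0\}$. Let $\mathcal I$ be the family of dyadic intervals in $I_0$ that are longer than $\delta/2$.

\emph{Pairs.} A pair of type $(1,2)$ is one of the following:
\begin{itemize}
\item $(\psi,\varphi)=(|b|,|\one_IH_\delta b|)$, with $b=b_{I,A,e}$ and $I\in\mathcal I$;
\item $(\psi,\varphi)=(|f|,|\mathcal P_zf|)$, with $z\in\C_+$ and $|f|/|U_1|^{s_1-1}$ bounded.
\end{itemize}
A pair of type $(2,1)$ is $(|b|,|\one_IH_\delta^*b|)$, with $b$ a dual test function on $I\in\mathcal I$. For a pair of type $(j,k)$, the functions $\psi/|U_j|^{s_j-1}$ and $\varphi/|U_k|$ are bounded. Each type is closed under positive multiples. By our normalization, finite families of type $(j,k)$ satisfy
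\begin{equation}\label{eq:pairs}
 \Big\|\Big(\sum_i\varphi_i^2\Big)^{1/2}\Big\|_{L^{s_k}(\mu_k)}\le\Big\|\Big(\sum_i\psi_i^2\Big)^{1/2}\Big\|_{L^{p_j}(\mu_j)} .
\end{equation}

\emph{Change of density.} If $p_j\le2$, apply Lemma~\ref{lem:weight} with $s=s_j$ and $G_0=|f_j|^{p_j-1}$. Let $\mathcal K_j$ consist of the single weight $G^{2-s_j}$ that it gives. If $p_j>2$, put $r_j=p_j/(p_j-2)=s_j/(2-s_j)$ and choose $\eta>0$ with $\norm{\eta|U_j|}_{s_j}\le1$. Let
\[
 \mathcal K_j=\{v\ge(\eta|U_j|)^{2-s_j}:\ \norm v_{L^{r_j}(\mu_j)}\le3\},
\]
a weakly compact convex set. In both cases, for nonnegative $\psi\in L^{p_j}$ and $\varphi\in L^{s_j}$ there is $v\in\mathcal K_j$ with
\begin{equation}\label{eq:star}
 \norm\psi_{p_j}^2\le C_0\int\psi^2v\dd\mu_j,\qquad
 \int\varphi^2v^{-1}\dd\mu_j\le C_0\norm\varphi_{s_j}^2 .
\end{equation}
For $p_j\le2$ this is H\"older's inequality. For $p_j>2$ take
\[
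 v=(\eta|U_j|)^{2-s_j}+(\psi/\norm\psi_{p_j})^{p_j-2}+(\varphi/\norm\varphi_{s_j})^{2-s_j},
\]
omitting a term if $\psi$ or $\varphi$ is zero.

To a pair of type $(j,k)$ associate the function
\[
 (v_1,v_2)\longmapsto\int\varphi^2v_k^{-1}\dd\mu_k-C_0^2\int\psi^2v_j\dd\mu_j
\]
on $\mathcal K_1\times\mathcal K_2$. It is finite, convex and weakly lower semicontinuous. Any finite sum of these functions is nonpositive at some point. Indeed, choose each $v_j$ by \eqref{eq:star} for the two square sums that live on $\mu_j$, and apply \eqref{eq:pairs}. Ky Fan's lemma gives $v_1,v_2$ such that
\begin{equation}\label{eq:L2pairs}
 \int\varphi^2v_k^{-1}\dd\mu_k\le C\int\psi^2v_j\dd\mu_j\qquad\text{for all pairs of type }(j,k).
\end{equation}
If $p_j>2$, apply Lemma~\ref{lem:weight} with $G_0=(v_j/3)^{1/(2-s_j)}$, and replace $v_j$ by $G^{2-s_j}\ge v_j/3$. This preserves \eqref{eq:L2pairs} with a larger $C$. Now both weights satisfy \eqref{eq:accr}. Moreover $\int|f_j|^2v_j\dd\mu_j\le3$. For $p_j>2$ this is H\"older's inequality, and for $p_j\le2$ it holds because $v_j\le|f_j|^{p_j-2}$ where $f_j\neq0$.

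\emph{The $L^2$ estimate.} We apply Proposition~\ref{prop:Tb} to the matrices $v_j^{-1/2}U_j$, which lie in $L^2(\mu_j)$. This amounts to regarding $H_\delta$ as an operator from $L^2(v_1\mu_1)$ to $L^2(v_2^{-1}\mu_2)$. The Poisson condition follows from \eqref{eq:L2pairs} for the operators $\mathcal P_z$, by density.

Let $J\in\mathcal I$, and let $g\in L^2(v_1\mu)$ be supported in $J$. Put $B=\int_Jm_JUU^*\dd\mu$. The vector $\int Ug\dd\mu$ is orthogonal to $\ker B$, so it equals $Be$ for some $e$. The test function $b=b_{J,A_J,e}=\one_Jm_JU^*e$ then has $\int Ub\dd\mu=\int Ug\dd\mu$. By \eqref{eq:accr},
\[
 \norm b_{L^2(v_1\mu)}^2\le Ke^*Be,\qquad
 e^*Be=\int\ip g{U^*e}\dd\mu\le\norm g_{L^2(v_1\mu)}(Ke^*Be)^{1/2}.
\]
Hence $\norm b_{L^2(v_1\mu)}\le K\norm g_{L^2(v_1\mu)}$, and \eqref{eq:L2pairs} controls $\one_JH_\delta b$. Any other dyadic interval longer than $\delta/2$ misses $I_0$ or meets it in a member of $\mathcal I$. The dual condition is checked in the same way. Proposition~\ref{prop:Tb} now gives
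\[
 \Big|\int\ip{H_\delta f_1}{f_2}\dd\nu\Big|\le C\norm{f_1}_{L^2(v_1\mu_1)}\norm{f_2}_{L^2(v_2\mu_2)}\le3C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Part (1) is a special case of Theorem~\ref{thm:M}. If $p\le2\le q$, Minkowski's inequality gives
\[
 \Big\|\Big(\sum\varphi_i^2\Big)^{1/2}\Big\|_q^2\le\sum\norm{\varphi_i}_q^2,\qquad
 \sum\norm{\psi_i}_p^2\le\Big\|\Big(\sum\psi_i^2\Big)^{1/2}\Big\|_p^2 .
\]
The same holds for $q'\le2\le p'$, and (2) follows. For (3), let the first column of $U$ be $(\beta^j)_{j=0}^k$, let the first row of $V$ be $\big((-1)^j\binom kj\beta^{k-j}\big)_{j=0}^k$, and let all other entries vanish. The only nonzero entry of $V(x)U(y)$ is $(\beta(x)-\beta(y))^k$. In particular $V(x)U(x)=0$ everywhere.
\end{proof}

\section{Proofs of the auxiliary lemmas}\label{sec:aux}
\subsection{Sensitivities}
\begin{proof}[Proof of Lemma~\ref{lem:sens}]
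Let $\rho(\xi)=\int_E|\ip\xi a|\dd\nu$. For almost every $x\in E$, the vector $a(x)$ is orthogonal to $\ker\rho$. Auerbach's lemma in $\C^d/\ker\rho$ gives at most $d$ vectors $\xi_i$ with $\rho(\xi_i)=1$ and the following property. Every $\xi$ with $\rho(\xi)\le1$ is, modulo $\ker\rho$, a combination of them with coefficients of modulus at most one. Thus $\tau_E\le\sum_i|\ip{\xi_i}a|$ almost everywhere, and $\int_E\tau_E\dd\nu\le d$. Monotonicity is clear from the definition.

For a unit vector $\zeta$ we have $|\ip\zeta{Ba(x)}|\le\tau_E(x)\rho(B^*\zeta)\le\tau_E(x)\int_E|Ba|\dd\nu$. This proves \eqref{eq:sens1}. Finally, put $u=Ba$ and $S=\int_Euu^*/|u|\dd\nu$. Then $\tr S=\int_E|u|\dd\nu$ and $\tr S^2\le\iint|\ip{u(x)}{u(x')}|$. So \eqref{eq:sens2} follows from $(\tr S)^2\le d\tr S^2$.
\end{proof}

\subsection{Accretive weights}
\begin{proof}[Proof of Lemma~\ref{lem:weight}]
Choose $\eta>0$ with $\norm{\eta|U|}_s\le1$. Let $E_I$ be the range of $\int_I|U|^{s-2}UU^*\dd\mu$. Consider families $D=(D_I)_{I\in\mathcal I}$ of matrices $D_I\ge0$ with range in $E_I$. Put
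\begin{gather*}
 A_I=\Big(\eta^2+\sum_{J\in\mathcal I,\ J\supseteq I}D_J\Big)^{1/2},\qquad
 G_I=|U^*A_I|,\qquad\lambda_I=\one_I\tr(U^*D_IU),\\
 G_*=\Big(\eta^2|U|^2+\sum_I\lambda_I\Big)^{1/2},\qquad G=G_0+G_* .
\end{gather*}
With $v$ and $m_I$ as in the statement, define
\[
 \mathcal F_I(D)=\int_I(m_I^2v+v^{-1}-Km_I)\,UU^*\dd\mu .
\]
For $D$ in a bounded set, the integrands are dominated by a multiple of $(G_0+|U|)^s$. So $\mathcal F_I$ is continuous. It is Hermitian, with range in $E_I$.

At each point, the numbers $G_I^2$ increase along the chain of intervals that contain the point. They start from $\eta^2|U|^2$, have increments $\lambda_I$, and end at $G_*^2$. For $\kappa>0$ and $0\le t'\le t$ we have $t^\kappa-t'^\kappa\eqsim_\kappa(t-t')t^{\kappa-1}$. Taking $\kappa=s-1$ and $\kappa=s/2$ gives, with $c=c(s)$,
\[
 \sum_I\lambda_IG_I^{2s-4}\le c\,G_*^{2s-2},\qquad
 \sum_I\lambda_IG_I^{s-2}\ge c^{-1}(G_*^s-\eta^s|U|^s).
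\]
Consequently
\[
 \ip{\mathcal F(D)}D:=\sum_I\tr(\mathcal F_I(D)D_I)\le(c+1)(1+\norm{G_*}_s)^s-Kc^{-1}(\norm{G_*}_s^s-1).
\]
Fix $K=K(s)$ so large that this is negative whenever $\norm{G_*}_s\ge2$.

By the choice of $E_I$, there is $R$ such that $\norm{G_*}_s\ge2$ whenever the Euclidean norm of $D$ is at least $R$. Let $\mathcal K$ be the compact convex set of families of norm at most $R$. By Brouwer's theorem, some $D\in\mathcal K$ is the nearest point of $\mathcal K$ to $D+\mathcal F(D)$. This means that
\[
 \ip{\mathcal F(D)}{D'-D}\le0\qquad(D'\in\mathcal K).
\]
Taking $D'=0$ shows that $\norm{G_*}_s<2$. Hence $\norm G_s\le3$ and $D$ has norm less than $R$. We may therefore obtain $D'$ by adding $\xi\xi^*$ to one $D_I$, for any small $\xi\in E_I$. This gives $\mathcal F_I(D)\le0$, which is \eqref{eq:accr}.
\end{proof}

\subsection{Resolvents and the Hardy inequality}
\begin{proof}[Proof of Lemma~\ref{lem:interp}]
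The adjugate $\det(I+tE)\,(I+tE)^{-1}$ is a polynomial in $t$ of degree less than $m$. Apply Lagrange interpolation at $t=1,\dots,m$, where $\det(I+tE)\le(1+m)^m$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hardy}]
Let $\xi_l=\sum_{j\le l}L_jf_j$. Fix $t\in\{1,\dots,d\}$ and put
\[
 \sigma_l=\min_{(g_j)}\Big\{\sum_{j\le l}\norm{g_j}^2+t\Big|B_l^{1/2}\Big(\xi_l-\sum_{j\le l}L_jg_j\Big)\Big|^2\Big\}.
\]
Let $r_l=\xi_l-\sum_{j\le l}L_jg_j$ at the minimum. Then $g_j=tL_j^*B_lr_l$, so $r_l=(I+tA_lB_l)^{-1}\xi_l$. Extending the minimizer by $g_{l+1}=f_{l+1}$ leaves the residual unchanged. Hence
\[
 \sigma_{l+1}\le\sigma_l-t|\beta_l^{1/2}r_l|^2+\norm{f_{l+1}}^2,
\]
where we set $B_{N+1}=0$ and $f_{N+1}=0$. Since $\sigma_1\le\norm{f_1}^2$, summation gives $\sum_l|\beta_l^{1/2}r_l|^2\le\sum_j\norm{f_j}^2$. By Lemma~\ref{lem:interp} with $E=A_lB_l$ and $t_0=0$, the vector $\xi_l$ is a combination of the $d$ residuals $r_l$ with bounded coefficients.
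\end{proof}

\subsection{The theorem on the disc}
\begin{proof}[Proof of Proposition~\ref{prop:disc}]
Constants depend only on $d$ and $\Lambda$. Let $R$ be a smooth positive definite matrix function, let $\Xi$ be a harmonic vector, and let $\varphi=R^{-1}\Xi$. Differentiating twice gives
\begin{equation}\label{eq:energy}
 \Delta(\Xi^*R^{-1}\Xi)=2\sum_{j=1}^2|R^{1/2}\partial_j\varphi|^2-\varphi^*(\Delta R)\varphi .
\end{equation}
In particular, $\Xi^*R^{-1}\Xi$ is subharmonic when $R$ is harmonic. Introduce the $2d\times2d$ matrices
\[
 \bW=\begin{pmatrix}W_1&0\\0&W_2\end{pmatrix},\qquad
 S=\begin{pmatrix}I&0\\0&-I\end{pmatrix},\qquad
 \Sigma=\begin{pmatrix}0&I\\I&0\end{pmatrix}.
\]
Then $S\Sigma$ is skew-Hermitian, $S$ commutes with $\bW$, and $\norm{\bW^{1/2}\Sigma\bW^{1/2}}\le\Lambda$.

\emph{A global test function.} The function $\Theta=\bW+S\Sigma$ is real analytic on $\T$, and $\re\Theta>0$. Therefore $\Theta\ba=\bk$ on $\T$, with $\ba$ holomorphic and invertible on $\overline\D$ and $\bk$ antiholomorphic. This is the classical canonical factorization~\cite{GK}, and we recall its proof. The Toeplitz operator $T_\Theta$ on $H^2$ is coercive, hence invertible. Let $\ba=T_\Theta^{-1}I$ and $\bk=\Theta\ba$. Then $\bk$ has no positive frequencies. From $\ba=\Theta^{-1}\bk$ we see that the Fourier coefficients of $\ba$ decay exponentially, and then so do those of $\bk$. If $\ba(\zeta)\xi=0$ with $|\zeta|\le1$, then $\ba(z)\xi/(z-\zeta)$ lies in $\ker T_\Theta$, so $\xi=0$.

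The matrix $\bY=S\bk-\Sigma\ba$ is harmonic and satisfies
\begin{equation}\label{eq:Y}
 \Sigma\,\partial\bY=-\partial\ba\ \text{ in }\D,\qquad \bY=S\bW\ba\ \text{ on }\T .
\end{equation}
The antiholomorphic function $\ba^*S\bk$ equals $\ba^*(S\bW+\Sigma)\ba$ on $\T$. It is thus Hermitian on $\T$, and hence on $\overline\D$. So $\ba^*\bY$ is Hermitian. Also
\[
 \bQ:=\re(\ba^*S\bY)=\re(\ba^*\bk)
\]
is harmonic, with boundary values $\ba^*\bW\ba=\bY^*\bW^{-1}\bY$. Thus $\bQ>0$ on $\overline\D$. It follows that $\bY$ is invertible on $\overline\D$ and that $\bF=\ba\bY^{-1}$ is Hermitian.

\emph{Use of the local test functions.} Fix $z\in\D$ and $\xi\in\C^{2d}$, and put $a=\ba\xi$, $y=\bY\xi$. Let $X=(X_1,X_2)$ consist of the test functions for the two components of $a(z)$, so that $X(z)=\bW(z)a(z)$. By \eqref{eq:Y}, $a(z)=a+\Sigma\Cz y$ on $\overline\D$, and $a=\bW^{-1}Sy$ on $\T$. Hence \eqref{eq:sym} gives
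\[
 |\bW^{1/2}a|^2(z)=\E_z[X^*a(z)]=\E_z[X^*\bW^{-1}Sy]+\E_z[(\Sigma\Cz X)^*y].
\]
We have $\E_z|\bW^{-1/2}y|^2=\xi^*\bQ(z)\xi$. The hypothesis and the Cauchy--Schwarz inequality now show that, at $z$,
\[
 |\bW^{1/2}a|\le2\Lambda(\xi^*\bQ\xi)^{1/2}.
\]
On the other hand, $\xi^*\bQ\xi=\re a^*Sy\le|\bW^{1/2}a|\,|\bW^{-1/2}y|$. Combining the two inequalities,
\begin{equation}\label{eq:RH}
 \norm{\bW^{1/2}\bF\bW^{1/2}}\le4\Lambda^2,\qquad
 \bY^*\bW^{-1}\bY\le\bQ\le4\Lambda^2\,\bY^*\bW^{-1}\bY .
\end{equation}
The lower bound for $\bQ$ comes from subharmonicity.

\emph{A square function estimate.} Let $\Xi$ be a harmonic $\C^{2d}$-valued function and put $g=\bY^{-1}\Xi$. We claim that
\begin{equation}\label{eq:sq}
 \Gamma_z\Big(\sum_j|\bQ^{1/2}\partial_jg|^2\Big)\le C\,\E_z|\bW^{-1/2}\Xi|^2 .
\end{equation}
Let $\bR=\bY\bQ^{-1}\bY^*$. By \eqref{eq:RH}, $(4\Lambda^2)^{-1}\bW\le\bR\le\bW$, and $\bR=\bW$ on $\T$. For a constant vector $\zeta$, formula \eqref{eq:energy} applied to $\bQ$ and $\bY^*\zeta$ gives
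\[
 \zeta^*(\Delta\bR)\zeta=2\sum_j|\bQ^{1/2}\partial_j(\bQ^{-1}\bY^*)\zeta|^2\ge0 .
\]
With $\varphi=\bR^{-1}\Xi$ we have $g=\bQ^{-1}\bY^*\varphi$. The product rule and \eqref{eq:energy} therefore yield
\[
 \sum_j|\bQ^{1/2}\partial_jg|^2\le2\sum_j|\bR^{1/2}\partial_j\varphi|^2+\varphi^*(\Delta\bR)\varphi
 =\Delta(\Xi^*\bR^{-1}\Xi)+2\varphi^*(\Delta\bR)\varphi .
\]
The Green potential of the first term on the right is at most $\E_z|\bW^{-1/2}\Xi|^2$.

For the second term put $\bR_t=\bW+t(\bW-\bR)$ and $\varphi_t=\bR_t^{-1}\Xi$. If $t\ge1$, then $\Delta\bR_t=-t\Delta\bR$, so \eqref{eq:energy} gives $\varphi_t^*(\Delta\bR)\varphi_t\le\Delta(\Xi^*\bR_t^{-1}\Xi)$. Hence
\[
 \Gamma_z[\varphi_t^*(\Delta\bR)\varphi_t]\le\E_z|\bW^{-1/2}\Xi|^2 .
\]
The eigenvalues of $E=\bW^{-1}(\bW-\bR)$ lie in $[0,1-(4\Lambda^2)^{-1}]$, and $\varphi=\varphi_{-1}$. By Lemma~\ref{lem:interp}, $\varphi$ is at each point a combination of $\varphi_1,\dots,\varphi_{2d}$ with coefficients bounded by $C$. Since $\Delta\bR\ge0$, this proves \eqref{eq:sq}.

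\emph{The main identity.} For harmonic $\Xi',\Xi$, define pointwise the Hermitian form
\[
 \mathcal B(\Xi',\Xi)=\Delta(\Xi'^*\bF\Xi)+4(\partial\Xi')^*\Sigma\,\partial\Xi .
\]
If $\Xi=\bY\xi$ with $\xi$ constant, it equals $4(\partial\Xi')^*(\partial\ba+\Sigma\partial\bY)\xi$, which vanishes by \eqref{eq:Y}. To evaluate $\mathcal B(\Xi,\Xi)$ at a point $w$, we may therefore replace $\Xi$ by $\Xi-\bY g(w)$. This function vanishes at $w$, and its derivatives there are $\bY\partial_jg$. Thus
\[
 \mathcal B(\Xi,\Xi)=2\sum_j(\bY\partial_jg)^*\bF(\bY\partial_jg)+4(\bY\partial g)^*\Sigma(\bY\partial g).
\]
By \eqref{eq:RH} and the bound for $\Sigma$, $|\mathcal B(\Xi,\Xi)|\le C\sum_j|\bQ^{1/2}\partial_jg|^2$. By \eqref{eq:RH} and subharmonicity, both $|\E_z[\Xi^*\bF\Xi]|$ and $|\Xi^*\bF\Xi|(z)$ are at most $C\,\E_z|\bW^{-1/2}\Xi|^2$. Apply $\Gamma_z$ to the definition of $\mathcal B$, with $\Xi=(\Phi,\Psi)$. Then \eqref{eq:sym} and \eqref{eq:sq} give
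\[
 2\re\E_z[\Psi^*\Cz\Phi]\le C_1\big(\E_z|W_1^{-1/2}\Phi|^2+\E_z|W_2^{-1/2}\Psi|^2\big).
\]
Taking for $\Psi$ the harmonic extension of $C_1^{-1}W_2\Cz\Phi|_\T$ completes the proof.
\end{proof}

\subsection{The local \texorpdfstring{$Tb$}{Tb} theorem}
\begin{proof}[Proof of Proposition~\ref{prop:Tb}]
Norms are $L^2$ norms, and constants depend only on $d$ and $\Lambda$. Put
\[
 \Cau f(w)=\int\frac{U(y)f(y)}{w-y}\dd\mu(y),\qquad
 T_\varepsilon f(x)=V(x)\,\Cau f(x+i\varepsilon),\qquad T=T_\delta .
\]
The dual of $T$ is $-T^*$. Partial fractions give
\begin{equation}\label{eq:res}
 \Cau f(\zeta)-\Cau f(w)=(\zeta-w)\,\Cau(fk_w)(\zeta).
\end{equation}

\emph{Single scales.} Let $I$ be an interval, and let $k$ be a scalar kernel supported in $I\times I$ with $|k|\le\kappa$. The Poisson condition at height $|I|$ above the center of $I$ shows that the operator with kernel $k(x,y)V(x)U(y)$ has Hilbert--Schmidt norm at most
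\begin{equation}\label{eq:HS}
 \kappa\Big(\tr\int_IV^*V\dd\nu\int_IUU^*\dd\mu\Big)^{1/2}\le C\kappa|I| .
\end{equation}
The scalar kernels of $T_\delta-H_\delta$ and $T_{4\delta}-H_\delta$ are $O(\delta/(\delta^2+|x-y|^2))$. Split them into the parts $|x-y|\le\delta$ and $2^{j-1}\delta<|x-y|\le2^j\delta$, $j\ge1$. The $j$th part is block tridiagonal for a partition into intervals of length $2^j\delta$, so its norm is $O(2^{-j})$ by \eqref{eq:HS}. Hence
\begin{equation}\label{eq:trunc}
 \norm{T_\delta-H_\delta}+\norm{T_{4\delta}-H_\delta}\le C .
\end{equation}

\emph{Distant scales.} Let $\im w\ge\delta$, and let $(E_j)$ be a partition of $\R$ with $2^j\le|t-w|\le2^{j+2}$ on $E_j$. We claim that
\begin{equation}\label{eq:far}
 \Big\|\sum_{|j-l|\ge4}\one_{E_l}T\one_{E_j}\Big\|\le C .
\end{equation}
By duality it is enough to treat $l\ge j+4$. For $x\in E_l$ and $y\in E_j$,
\[
 \frac1{x+i\delta-y}=\frac1{x-w}+O(2^{j-2l}).
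\]
By \eqref{eq:HS}, the error terms give blocks of norm $O(2^{j-l})$, and Schur's test sums them. For the main term use Lemma~\ref{lem:hardy}, with
\[
 L_jf=\int_{E_j}Uf\dd\mu,\qquad \beta_j=\int_{E_{j+4}}\frac{V^*V}{|x-w|^2}\dd\nu(x).
\]
Its hypothesis holds up to a constant, because $A_j\le C2^jW_1$ and $B_j\le C2^{-j}W_2$ at the point $\re w+i2^j$. This proves \eqref{eq:far}.

Suppose next that $x$ and $y$ are confined to opposite sides of a point $x_0$, and take $w=x_0+i\delta$. Then $|x+i\delta-y|\ge|x-w|$, so \eqref{eq:HS} bounds the blocks with $|j-l|\le3$ as well. Together with \eqref{eq:far}, this gives
\begin{equation}\label{eq:adj}
 \norm{\one_{\R\setminus J}T\one_J}\le C\qquad\text{for every interval }J .
\end{equation}

\emph{Test functions attached to points.} Let $\im w\ge\delta$ and $e\in\C^d$. We construct $f$ such that
\begin{equation}\label{eq:K}
 \int P_wUf\dd\mu=W_1(w)e,\qquad
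 \im w\,\big(\norm{fk_w}^2+\norm{T(fk_w)}^2\big)\le Ce^*W_1(w)e .
\end{equation}
The maximal dyadic intervals $J$ with $|J|\le\operatorname{dist}(w,J)$ partition $\R$. They satisfy $|J|>\delta/2$ and $|J|\le|t-w|\le4|J|$ on $J$, and at most eight of them have any given length. Let $b_J$ be the function that the hypothesis assigns to $g=\one_JP_wU^*e$, and put $f=\sum_Jb_J/P_w$. The identity in \eqref{eq:K} is then clear.

We have $fk_w=\sum_Jf_J$ with $f_J(y)=b_J(y)(y-\bar w)/\im w$, and
\[
 \im w\;Tf_J(x)=(x+i\delta-\bar w)\,Tb_J(x)-V(x)\int Ub_J\dd\mu .
\]
By the hypothesis, \eqref{eq:HS}, \eqref{eq:trunc} and \eqref{eq:adj},
\[
 \norm{f_J}+\norm{Tf_J}\le\frac{C|J|}{\im w}\norm{\one_JP_wU^*e}\le C\norm{\one_Jk_wU^*e}.
\]
Let $E_j$ be the union of those $J$ of length $2^j$. By \eqref{eq:far},
\[
 \norm{T(fk_w)}^2\le C\sum_J\big(\norm{f_J}^2+\norm{Tf_J}^2\big)\le C\norm{k_wU^*e}^2 .
\]
This proves \eqref{eq:K}. The dual statement is proved in the same way.

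\emph{Harmonic majorants.} Let $\Pi=\{\im w>2\delta\}$. Fix $z\in\Pi$ and $e\in\C^d$, and let $f$ satisfy \eqref{eq:K} at $z$. Define
\begin{gather*}
 F(x)=V(x)\big(\Cau f(x+i\delta)-\Cau f(z)\big),\\
 u(w)=\int P_w|F|^2\dd\nu,\qquad u_f(w)=\int P_w|f|^2\dd\mu .
\end{gather*}
By \eqref{eq:res}, $T(fk_z)=k_{z-i\delta}F$. Hence $u(z)+u_f(z)\le Ce^*W_1(z)e$.

Now let $w\in\overline\Pi$, $w'=w-i\delta$ and $c=\Cau f(w)-\Cau f(z)$. Again by \eqref{eq:res},
\[
 k_{w'}Vc=k_{w'}F-T(fk_w).
\]
Let $g$ satisfy the dual of \eqref{eq:K} for the point $w'$ and the vector $c$. Pair the last identity with $gk_{w'}\im w'$ in $L^2(\nu)$, and move $T$ onto $gk_{w'}$. The result is
\[
 c^*W_2(w')c\le C\big(c^*W_2(w')c\big)^{1/2}\big(u(w')^{1/2}+u_f(w)^{1/2}\big).
\]
Since $P_w/2\le P_{w'}\le2P_w$, we conclude that
\begin{equation}\label{eq:major}
 |W_2(w)^{1/2}(\Cau f(w)-\Cau f(z))|^2\le C\big(u(w)+u_f(w)\big)\qquad(w\in\overline\Pi).
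\end{equation}

\emph{Passage to the disc.} Identify $\Pi$ with $\D$ by a M\"obius map. The measures have compact support. So $W_1$, $W_2$, $u$, $u_f$ and $\Phi_f(w)=\int P_wUf\dd\mu$ extend harmonically to a neighborhood of $\overline\Pi\cup\{\infty\}$ in the Riemann sphere. Moreover $\Cz\Phi_f=\frac i2(\Cau f-\Cau f(z))$.

We apply Proposition~\ref{prop:disc} to $W_j^\varepsilon=W_j+\varepsilon I$ for a small $\varepsilon>0$. The $W_j$ are bounded on $\Pi$, so the Poisson condition holds with $2\Lambda$ in place of $\Lambda$. As the test function take $X=\Phi_f+\varepsilon e$, with $f$ as in the previous step. Then $X(z)=W_1^\varepsilon(z)e$, and the Cauchy--Schwarz inequality gives
\[
 |(W_1^\varepsilon)^{-1/2}X|^2\le u_f+\varepsilon|e|^2 .
\]
By \eqref{eq:major}, $\E_z|W_2^{1/2}\Cz X|^2\le Ce^*W_1(z)e$. By \eqref{eq:res},
\[
 \varepsilon\,\E_z|\Cau f-\Cau f(z)|^2\le\frac{\varepsilon\im z}\pi\int_\R|\Cau(fk_z)(t+2i\delta)|^2\dd t
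 \le\frac{\varepsilon\norm{U}_{L^2(\mu)}^2}{2\delta}\,u_f(z).
\]
So for small $\varepsilon$ the hypotheses hold at all $z$, with a constant that depends only on $d$ and $\Lambda$. The dual hypotheses hold by symmetry.

Proposition~\ref{prop:disc} now gives, for every $f\in L^2(\mu)$,
\[
 \E_z|W_2^{1/2}(\Cau f-\Cau f(z))|^2\le C\,\E_z|(W_1^\varepsilon)^{-1/2}\Phi_f|^2\le Cu_f(z).
\]
Take $z=iR$, multiply by $R$ and let $R\to\infty$. Fatou's lemma yields
\[
 \int_\R|W_2^{1/2}\Cau f|^2(t+2i\delta)\dd t\le C\norm f^2 .
\]
Finally, $\Cau f(x+4i\delta)=\pi^{-1}\int P_{t+2i\delta}(x)\,\Cau f(t+2i\delta)\dd t$. By Jensen's inequality, $\norm{T_{4\delta}f}^2$ is at most $\pi^{-1}$ times the left side of the last display. Together with \eqref{eq:trunc}, this bounds $H_\delta$.
\end{proof}

\end{document}
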